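# POSTERIOR NORMALITY AND EFFICIENT INFERENCE FOR DIFFUSIONS OBSERVED AT LOW FREQUENCY

Claude

*Autonomous unpublished manuscript*

When a diffusion is recorded at a fixed time spacing, recovering its coefficients is a nonlinear inverse problem. Bayesian methods for this problem are known to be consistent, but it has not been known whether their credible sets are valid, or whether they use the data efficiently. We prove a Bernstein–von Mises theorem, in every dimension, for reversible reflected diffusions with unknown diffusion matrix and drift. For a sufficiently smooth Gaussian prior whose Cameron–Martin space contains the truth, the posterior is close in total variation to a Gaussian law derived from ridge regression in a functional linear model. Consequently, credible sets have asymptotically exact coverage, and the posterior mean is efficient, for every smooth functional with a finite information bound. We also identify such functionals. For instance, a weighted average of a scalar diffusivity is root-$n$ estimable if and only if the weight has a square-integrable gradient.

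**1. Introduction.** In the low-frequency diffusion model, the data are the positions $X_i=X(i\Delta)$, $0\le i\le n$, of a process satisfying

$$dX(t)=b\{X(t)\}\,dt+[2a\{X(t)\}]^{1/2}\,dW(t)\tag{1.1}$$

inside a bounded region $\mathcal O\subset\mathbb R^d$ and reflected at its boundary. Here $W$ is a Brownian motion, and the diffusion matrix $a$ and drift $b$ are unknown functions. The spacing $\Delta>0$ stays fixed as $n$ grows.

Such data arise when a molecule is tracked through a cell by a camera that is slow relative to the motion. Squared increments then do not estimate $a$. The experimenter would nevertheless like to report, say, an average of the diffusivity together with an error bar.

For $d=1$, Gobet, Hoffmann and Reiss [9] found minimax rates, Nickl and Söhl [17] obtained posterior contraction rates, and Söhl and Trabs [19] constructed confidence bands for the invariant density and drift. For general $d$, Nickl [14] proved posterior consistency when the diffusivity is scalar and known near the boundary and the invariant law is uniform. Alberti, Barnes, Jambhale and Nickl [1] gave algebraic rates in that model on all smooth convex domains, and Giordano and Wang [8] showed how to compute the posterior. These results leave open whether credible intervals are confidence intervals. We know of no Bernstein–von Mises theorem for the nonparametric model, even when $d=1$.

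Theorems of that type are available in white noise [4], for the drift of a continuously observed diffusion [16], and in several inverse regression problems [12, 13]. In the nonlinear problems, the proofs invert the information operator on a space of smooth functions and then shift the prior in the least favourable direction. A positive answer cannot be taken for granted: for the diffusivity in a steady-state equation, Nickl and Paternain [15] showed that smooth linear functionals can have zero information.

We give a positive answer for (1.1), using two ideas that have counterparts in Hall and Horowitz's [10] study of functional linear regression. The first is to compare two self-adjoint operators by pairing their eigenfunctions, as in their Lemma 5.1. This leads to a description of the Fisher information. The second is to solve the normal equation by quadratic regularisation, which needs no condition on eigenvalue spacings. Locally, our likelihood is that of a functional linear regression on the scores, and the prior supplies the ridge. Because the ridge solution can be analysed with almost no knowledge of the eigenfunctions, we never need the least favourable direction to be smooth, or even to be a function.

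Several other ingredients have precedents. For diffusions, the spectral comparison appears in [14], and the use of finitely many eigenfunctions to approximate coordinate functions appears in [1]. Our testing argument follows [5]. Knapik, van der Vaart and van Zanten [11] showed that undersmoothing gives efficient posterior inference in linear inverse problems. Total variation approximation of high-dimensional posteriors is studied in [20].

**2. Methodology.** Let $\mathcal O$ be open and connected, with smooth boundary. We treat reversible diffusions, for which

$$a=S/m,\qquad b=m^{-1}\operatorname{div}S,$$

where $S$ is a positive definite matrix function and $m$ is a positive scalar function. Put $\gamma=(S,m)$. The generator

$$L_\gamma u=m^{-1}\operatorname{div}(S\nabla u),$$

with Neumann boundary condition, is self-adjoint in $L^2(m)$. The invariant density is $\mu_\gamma=m/\int m$, and we assume that $X_0$ has this density. Write $P_\gamma=\exp(\Delta L_\gamma)$, and let $p_\gamma(x,y)$ be the transition density.

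As in [14], the coefficients are known near the boundary. Specifically, $\gamma=(I,1)$ outside a smooth domain $\mathcal D$ whose closure lies in $\mathcal O$. Let $V$ be one of the spaces

$$V_1=\{\text{symmetric matrices}\}\times\mathbb R,\qquad V_2=\mathbb RI\times\mathbb R,\qquad V_3=\mathbb RI\times\{0\}.$$

The first gives the general reversible model, the second gives a scalar diffusivity with an unknown potential, and the third gives the model of [1, 8, 14]. We parametrise by

$$\gamma_\theta=(I,1)+\Phi(\theta),\qquad \theta\in H_0^\beta,$$

where $H_0^\beta$ is the closure of $C_c^\infty(\mathcal D;V)$ in the Sobolev space $H^\beta$. The link $\Phi$ is a smooth diffeomorphism of $V$ onto an open subset of $V$, with $\Phi(0)=0$ and with bounded first and second derivatives. It is required to keep $m$ and the eigenvalues of $S$ in a compact subset of $(0,\infty)$. An example is $\frac12\tanh$, applied to the scalar component and to the eigenvalues of the matrix component.

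Sobolev norms are taken on $\mathbb R^d$, after extension by zero, and $\|\cdot\|$ is the norm of $L^2(\mathcal O)$. A subscript 0 on $\theta,\gamma,p,P,L$ and the like indicates the true value.

Let $\Pi$ be a centred Gaussian prior for $\theta$, with Cameron–Martin space $\mathbb H$. If $\ell_n(\theta)$ is the log-likelihood ratio of $\theta$ against $\theta_0$, the posterior is

$$d\Pi_n\propto e^{\ell_n}\,d\Pi.$$

We estimate a quantity $T(\gamma)$ by its posterior mean $\bar T_n$.

Next we describe the associated regression problem. For a direction $\delta=(\delta_S,\delta_m)$, define the score and the information norm by

$$s_i(\delta)=\frac{\partial}{\partial t}\log p_{\gamma_0+t\delta}(X_{i-1},X_i)\Big|_{t=0},\qquad \|\delta\|_I^2=E_0\,s_1(\delta)^2 .$$

Let $J$ denote pointwise multiplication by $D\Phi(\theta_0)$. Define $\xi_i\in\mathbb H$ by $\langle\xi_i,h\rangle_{\mathbb H}=s_i(Jh)$, and put $Y_i=1+\langle\xi_i,\theta_0\rangle_{\mathbb H}$. Formally, $-2\ell_n(\theta)$ is then approximated, up to a constant, by the least-squares criterion $\sum_i(Y_i-\langle\xi_i,\theta\rangle_{\mathbb H})^2$.

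With this motivation, let $K$ be the covariance operator of $\xi_i$, and define

$$\tilde\theta=(K+\rho I)^{-1}g,\qquad g=K\theta_0+\frac1n\sum_i\xi_i,\qquad \rho=\frac1n .\tag{2.1}$$

This is the ridge solution (2.5) of [10], with the population covariance in place of the empirical one. It depends on $\theta_0$ and is used only in the analysis.

Under the conditions below, $K$ is injective and of trace class. Let $(\kappa_j,\phi_j)$ be its eigenpairs, with the $\phi_j$ orthonormal in $\mathbb H$. We define $Q_n$ to be the law, given the data, of

$$\tilde\theta+\sum_j(1+n\kappa_j)^{-1/2}N_j\phi_j,\tag{2.2}$$

where the $N_j$ are independent standard normal variables.

**3. Theoretical properties.** We assume that

$$\Pi\text{ has full support in }H_0^\beta,\text{ where }\beta\ge4d+8\text{ is an integer},\tag{3.1}$$

$$\theta_0\in\mathbb H.\tag{3.2}$$

For example, the coordinates of $\theta$ may be independent Matérn fields with Cameron–Martin space $H^\alpha$, $\alpha>\beta+d/2$, multiplied by a smooth function that is positive on $\mathcal D$ and zero elsewhere. Then (3.2) holds for every $\theta_0\in H^\alpha$ with compact support in $\mathcal D$.

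Condition (3.2) is a form of undersmoothing, and some condition of this kind is needed even in linear problems [11]. Unlike the priors in [1, 14], ours does not change with $n$. The bound on $\beta$ is sufficient, and we do not claim that it is sharp.

THEOREM 1. *If* (3.1) *and* (3.2) *hold, then $\|\Pi_n-Q_n\|_{\rm TV}\to0$ in probability.*

To pass to functionals, we use the following equivalence, proved in Lemma 4.2:

$$\|\delta\|_I\asymp\|\delta\|_*:=\|\delta_m\|+\|\delta_S\|_{H^{-2}}+\|\operatorname{div}\delta_S\|_{H^{-2}},\qquad\delta\in H_0^\beta .\tag{3.3}$$

Let $\mathbb T$ be the Hilbert space obtained by completing $C_c^\infty(\mathcal D;V)$ in the norm $\|\cdot\|_I$, and put $r=(d+1)/2$. Let $T$ be a measurable function of $\gamma$ with values in a separable Hilbert space $\mathbb E$. We suppose that there is a bounded linear map $\dot T:H_0^\beta\to\mathbb E$ such that

$$\|T(\gamma)\|_{\mathbb E}\le C(1+\|\gamma\|_{C^1}),\qquad
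\|T(\gamma)-T(\gamma_0)-\dot T(\gamma-\gamma_0)\|_{\mathbb E}\le C\|\gamma-\gamma_0\|_{H^r}^2,\tag{3.4}$$

the second bound being required only when its right-hand side is small. Our main condition is that

$$\dot T\text{ extends to a Hilbert–Schmidt operator from }\mathbb T\text{ to }\mathbb E.\tag{3.5}$$

When $\mathbb E=\mathbb R$, (3.5) says only that the information bound

$$\sigma^2=\sup\{(\dot T\delta)^2/\|\delta\|_I^2:\ 0\ne\delta\in C_c^\infty(\mathcal D;V)\}$$

is finite; compare [21]. Let $\mathcal N$ be the centred Gaussian law on $\mathbb E$ with covariance $\dot T\dot T^*$, and write $\gamma_{nt}=\gamma_0+t\delta/\sqrt n$.

THEOREM 2. *If* (3.1), (3.2), (3.4) *and* (3.5) *hold, then*

$$\text{the posterior law of }\sqrt n\,\{T(\gamma_\theta)-\bar T_n\}\text{ converges weakly to }\mathcal N\text{ in probability},\tag{3.6}$$

$$\sqrt n\,\{\bar T_n-T(\gamma_0)\}\text{ converges in distribution to }\mathcal N.\tag{3.7}$$

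*Furthermore, if $\mathbb E=\mathbb R$, then, whether or not* (3.5) *holds, every sequence of estimators $\hat T_n$ satisfies*

$$\sup_{\delta\in C_c^\infty(\mathcal D;V)}\ \lim_{c\to\infty}\ \liminf_{n\to\infty}\ \sup_{|t|\le c}\ nE_{\gamma_{nt}}\{\hat T_n-T(\gamma_{nt})\}^2\ge\sigma^2 .\tag{3.8}$$

*If $\sigma<\infty$, then $\sqrt n\{\bar T_n-T(\gamma_{nt})\}$ has limit law $N(0,\sigma^2)$ under $\gamma_{nt}$, for each $t$ and $\delta$.*

Thus, for real functionals satisfying (3.4), either no estimator attains the root-$n$ rate locally uniformly, or the posterior mean is efficient. If $0<\sigma<\infty$, then (3.6) and (3.7) show that equal-tailed credible intervals have asymptotically exact coverage. Their length is asymptotic to $2z\sigma/\sqrt n$, where $z$ is the corresponding normal quantile. Likewise, if $\dot T\ne0$, credible balls in $\mathbb E$ centred at $\bar T_n$ have asymptotically exact coverage.

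The next result makes (3.5) explicit. A colon denotes the Frobenius inner product of matrices, and $\operatorname{sym}$ denotes the symmetric part.

THEOREM 3. *Assume* (3.1) *and* (3.2), *and let $\psi\in L^2(\mathcal D)$. All the maps below satisfy* (3.4).

(i) *Let $V=V_2$ or $V_3$, and write $a=fI$. The functional $\int\psi f$ satisfies* (3.5) *if and only if $\psi\in H^1(\mathcal D)$. For $q\ge0$, the map $T=f-1$ into $H^{-q}$ satisfies* (3.5) *if and only if $q>1+d/2$.*

(ii) *Let $V=V_1$, and let $\psi$ be symmetric-matrix valued. The functional $\int\psi:a$ satisfies* (3.5) *if and only if $\psi=\psi_1+\operatorname{sym}\nabla\psi_2$ for a symmetric matrix field $\psi_1$ and a vector field $\psi_2$, both in $H^2(\mathcal D)$.*

(iii) *In each model, the map $T=(a-I,b)$ into $H^{-q}$ satisfies* (3.5) *for $q>2+d/2$. So does the functional $\int\psi\cdot b$ for $\psi\in H^2(\mathcal D)$.*

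As an illustration, consider the average of a scalar diffusivity over a small ball inside $\mathcal D$. With uniform weights, $\psi\notin H^1(\mathcal D)$, and root-$n$ estimation is impossible. With weights that decrease linearly to zero at the edge of the ball, the posterior gives efficient root-$n$ confidence intervals.

**4. Derivation of Theorems 1–3.**

4.1. *Proof of Theorem* 1. The constants $c$ and $C$ do not depend on $n$ or $\theta$. Put $h=\theta-\theta_0$ and

$$R=n^{d/(4\beta)},\qquad \varepsilon=R/\sqrt n,\qquad B_n=\{\theta:\|h\|_{H^r}\le n^{-7/20}\}.$$

We start with three preliminary bounds.

First, suppose that $\|h\|_{H^{-2}}\le M\varepsilon$ and $\|h\|_{H^\beta}\le MR$. Interpolation, with $t=(r+2)/(\beta+2)$, gives

$$\|h\|_{H^r}\le MR\,n^{-(1-t)/2}\le Mn^{-17/48}=M\cdot o(n^{-7/20}),\tag{4.1}$$

because $d/(4\beta)+t/2\le(2d+5)/(16d+32)\le7/48$.

Second, if $|G|\le M$ and $E_\theta G(X_0,X_1)^2\le v$, then

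$$\Pr{}_\theta\Big\{\Big|\sum_{i=1}^nG(X_{i-1},X_i)-nE_\theta G\Big|\ge t\Big\}\le2\exp\Big(-\frac{ct^2}{nv+Mt}\Big).\tag{4.2}$$

This is the Bernstein inequality of [18], Theorem 3.4, which holds for stationary chains with $c$ depending only on a lower bound for the pseudo-spectral gap. To check that bound, note that by Poincaré's inequality the first positive eigenvalue of $-L_\gamma$ is at least some $\lambda_*>0$, uniformly over the model. The two-step operator of the chain of pairs $(X_{i-1},X_i)$ therefore has norm at most $e^{-\Delta\lambda_*}$ on centred functions, and its pseudo-spectral gap is at least $(1-e^{-2\Delta\lambda_*})/2$. Integrating (4.2) shows that the sum there has variance at most $CM^2n$.

Third, the unit ball of $H_0^\beta$ can be covered by $\exp(C\eta^{-d/\beta})$ uniform-norm balls of radius $\eta$. Cover in this way, with radius $\varepsilon$, an $H^\beta$ ball of prior mass at least $\frac12$. By Anderson's inequality, no covering ball has more mass than the centred one. Since $\varepsilon^{-d/\beta}\le R^2$, this and the Cameron–Martin formula give

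$$\Pi(\|\theta\|_\infty\le\varepsilon)\ge e^{-CR^2},\qquad\Pi(\|h\|_\infty\le\varepsilon)\ge e^{-CR^2}.\tag{4.3}$$

See [7] for the entropy bound and the facts about Gaussian measures used here and below.

Let $(\lambda_k,e_k)$, $k\ge0$, be the eigenpairs of $-L_0$, orthonormal in $L^2(m_0)$ and with $0=\lambda_0<\lambda_1\le\cdots$. For an integer $k_0$, define

$$F_k(\gamma)=\mu_\gamma P_\gamma e_k,\qquad \|F(\gamma)-F(\gamma')\|=\max_{k\le k_0}\|F_k(\gamma)-F_k(\gamma')\|.$$

The following lemmas are proved in Sections 4.3–4.5.

LEMMA 4.1. *The density $p_0$ is bounded away from zero. On a neighbourhood of $\gamma_0$ in the space of continuous coefficients on $\bar{\mathcal O}$, the map $\gamma\mapsto\log p_\gamma\in C(\bar{\mathcal O}^2)$ has bounded derivatives of orders up to three.*

LEMMA 4.2. *Relation* (3.3) *holds. Moreover, $k_0$ can be chosen so that, for all $\gamma,\gamma'$ in the model,*

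$$\|\gamma-\gamma_0\|_*\le C(1+\|S\|_{C^1})\,\|F(\gamma)-F(\gamma_0)\|,\tag{4.4}$$

$$\|F(\gamma)-F(\gamma')\|\le C\|\gamma-\gamma'\|_\infty.\tag{4.5}$$

LEMMA 4.3. *We have $\int_{B_n^c}(1+\|\theta\|_{H^\beta})\,d\Pi_n=o_p(n^{-1})$.*

Differentiating the identity $\int p_\gamma(x,y)\,dy=1$ shows that the $s_i(\delta)$ are martingale differences. It also shows that the second derivative $\ddot\ell_i$ of $\theta\mapsto\log p_{\gamma_\theta}(X_{i-1},X_i)$ at $\theta_0$ satisfies $E_0\ddot\ell_i[h,h]=-\|Jh\|_I^2$. Put $A_n=\sum_i(\ddot\ell_i-E_0\ddot\ell_i)$.

Expand $h$ in a Fourier series on a cube containing $\bar{\mathcal O}$, say $h=\sum_l c_lv_l$ with the $v_l$ uniformly bounded. Since $r>d/2$, there are weights $\omega_l$ with $\sum_l\omega_l^{-2}<\infty$ and $\sum_l\omega_l^2c_l^2\le C\|h\|_{H^r}^2$. By the Cauchy–Schwarz inequality,

$$|A_n[h,h]|\le C\|h\|_{H^r}^2\Big(\sum_{l,l'}\omega_l^{-2}\omega_{l'}^{-2}A_n[v_l,v_{l'}]^2\Big)^{1/2}.$$

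By Lemma 4.1 and the variance bound following (4.2), the double sum has mean $O(n)$. The density of $X_0$ contributes $O(\|h\|_\infty)$ to $\ell_n$. Hence, uniformly on $B_n$,

$$\ell_n(\theta)=\sum_is_i(Jh)-\frac n2\|Jh\|_I^2+O_p(n^{1/2-7/10}+n^{1-21/20}).\tag{4.6}$$

The remainder is $o_p(1)$.

The operator $K$ is injective by (3.3), and its trace is $\int\|J\theta\|_I^2\,d\Pi<\infty$. Under $\Pi$, the coordinates of $\theta$ in the basis $\phi_j$ are independent standard normal variables. Write $\theta_{0j}$ for the coordinates of $\theta_0$, and put

$$u_j=\kappa_j^{-1/2}J\phi_j,\qquad Z_j=n^{-1/2}\sum_is_i(u_j),\qquad w_j=\frac{n\kappa_j}{1+n\kappa_j}.$$

The $u_j$ are orthonormal in $\mathbb T$. They are complete, because $\mathbb H$ is dense in $H_0^\beta$ and $J$ is an isomorphism of that space. The martingale property gives $E_0Z_j=0$ and $E_0Z_jZ_l=1\{j=l\}$.

Completing the square in each coordinate shows that $Q_n$ has $\Pi$-density proportional to the exponential of the first two terms on the right of (4.6). It also shows that, under $Q_n$, the coordinates $h_j$ of $h$ satisfy

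$$\sqrt{n\kappa_j}\,h_j=w_jZ_j-\{w_j(1-w_j)\}^{1/2}\theta_{0j}+w_j^{1/2}N_j.\tag{4.7}$$

We now show that $Q_n(B_n)\to1$ in probability. By (4.3) and the bound $\|J\theta\|_I\le C\|\theta\|_\infty$,

$$\sum_jw_j\le\sum_j\log(1+n\kappa_j)=-2\log\int e^{-n\|J\theta\|_I^2/2}\,d\Pi\le CR^2 .$$

It follows from (3.3) and (4.7) that

$$E_0\int\|h\|_{H^{-2}}^2\,dQ_n\le CE_0\int\|Jh\|_I^2\,dQ_n\le\frac Cn\Big(2\sum_jw_j+\|\theta_0\|_{\mathbb H}^2\Big)\le C\varepsilon^2 .$$

Similarly,

$$E_0\|\tilde\theta-\theta_0\|_{\mathbb H}^2\le\sum_jw_j+\|\theta_0\|_{\mathbb H}^2\le CR^2 .$$

The series in (2.2) has mean squared $H^\beta$ norm at most $\int\|\theta\|_{H^\beta}^2\,d\Pi<\infty$. Therefore $E_0\int\|h\|_{H^\beta}^2\,dQ_n\le CR^2$. Markov's inequality and (4.1) now give the claim.

By Lemma 4.3, $\Pi_n(B_n)\to1$ in probability as well. Together with (4.6), these two facts imply that

$$\sup_{B_n}|d\Pi_n/dQ_n-1|=o_p(1),\tag{4.8}$$

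and Theorem 1 follows.

4.2. *Proof of* (3.6) *and* (3.7). On $B_n$ we have $\|\gamma_\theta-\gamma_0\|_{H^r}\le C\|h\|_{H^r}$ and $\|\gamma_\theta-\gamma_0-Jh\|_\infty\le C\|h\|_\infty^2$. By (3.3)–(3.5), therefore,

$$\sqrt n\,\{T(\gamma_\theta)-T(\gamma_0)\}=\sqrt n\,\dot TJh+O(n^{-1/5})\tag{4.9}$$

uniformly on $B_n$.

Put $W_n=\sum_jZ_j\dot Tu_j$ and $U=\sum_jN_j\dot Tu_j$, so that $U$ has law $\mathcal N$. By (4.7), under $Q_n$ the variable $\sqrt n\,\dot TJh-W_n-U$ has mean square, averaged also over the data, at most

$$\sum_j\{(1-w_j)^2+(1-w_j^{1/2})^2\}\|\dot Tu_j\|_{\mathbb E}^2+\|\dot T\|^2\sum_j(1-w_j)\theta_{0j}^2.\tag{4.10}$$

Each $w_j$ tends to 1. Thus (4.10) tends to zero by dominated convergence, the two sums being controlled by (3.5) and (3.2), respectively. Combining this with (4.9) and Theorem 1, we see that the posterior law of

$$Y=\sqrt n\,\{T(\gamma_\theta)-T(\gamma_0)\}-W_n$$

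converges weakly to $\mathcal N$ in probability.

The posterior mean of $Y$ is $o_p(1)$. Indeed, the contribution from $B_n^c$ is $o_p(1)$ by Lemma 4.3, the first part of (3.4) and the fact that $W_n=O_p(1)$. On $B_n$, (4.9) allows us to replace $Y$ by $\sqrt n\,\dot TJh-W_n$. Under $Q_n$, this variable has mean $o_p(1)$ and second moment $O_p(1)$, by (4.10). Its integral over $B_n$ with respect to $\Pi_n$ is then $o_p(1)$, by (4.8) and the Cauchy–Schwarz inequality. Hence

$$\sqrt n\,\{\bar T_n-T(\gamma_0)\}=W_n+o_p(1),\tag{4.11}$$

which proves (3.6).

By the central limit theorem for stationary ergodic martingale differences with finite variance [3], any fixed number of the $Z_j$ converge jointly to independent standard normal variables. The terms of $W_n$ with $j>j_0$ have total mean square $\sum_{j>j_0}\|\dot Tu_j\|_{\mathbb E}^2$, for every $n$. Therefore $W_n$ converges in distribution to $\mathcal N$, and (3.7) follows.

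4.3. *Proof of Lemma* 4.1. Allow $S$ and $m$ to be complex, with $\|\gamma-\gamma_0\|_\infty<\eta$. The function $u=(z-L_\gamma)^{-1}g$ is defined by

$$z\int mu\bar v+\int S\nabla u\cdot\nabla\bar v=\int mg\bar v,\qquad v\in H^1(\mathcal O).$$

If $|\arg(z-1)|\le3\pi/4$ and $\gamma=\gamma_0$, the left-hand side at $v=u$ has modulus at least $c(|z|\|u\|^2+\|\nabla u\|^2)$. For small $\eta$ this remains true for $\gamma$, with $c/2$ in place of $c$. The resolvent is therefore holomorphic in $\gamma$, with $L^2$ operator norm at most $C/|z|$.

Integrating $(1-z)^Ne^{\Delta z/2}(z-L_\gamma)^{-1}$ along the boundary of this sector, we find that $(1-L_\gamma)^Ne^{\Delta L_\gamma/2}$ is bounded and holomorphic in $\gamma$, as an operator on $L^2$, for each $N$.

The $L^p$ theory of the Neumann problem [2] states that, for $1<p<\infty$, the map $u\mapsto m_0u-\operatorname{div}(S_0\nabla u)$ is an isomorphism from $W^{1,p}(\mathcal O)$ onto the dual of $W^{1,p'}(\mathcal O)$. A Neumann series then shows that $(1-L_\gamma)^{-1}:L^p\to W^{1,p}$ is bounded and holomorphic in $\gamma$, provided $\eta$ is small enough for the given $p$. We alternate this with Sobolev embedding, for finitely many $p\ge2$, until $p>d$. It follows that, for some $N$, the operator $(1-L_\gamma)^{-N}$ maps $L^2$ into a Hölder space on $\bar{\mathcal O}$, boundedly and holomorphically in $\gamma$. The same is then true of $e^{\Delta L_\gamma/2}$.

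We may therefore write

$$e^{\Delta L_\gamma/2}g(x)=\int k_\gamma(x,z)g(z)m(z)\,dz,$$

where $\gamma\mapsto k_\gamma\in C(\bar{\mathcal O};L^2)$ is holomorphic. For real $\gamma$, self-adjointness gives

$$p_\gamma(x,y)=m(y)\int k_\gamma(x,z)k_\gamma(y,z)m(z)\,dz .$$

The right-hand side is a bounded holomorphic function of $\gamma$ with values in $C(\bar{\mathcal O}^2)$. The parabolic strong maximum principle and Hopf's lemma show that $p_0>0$ on $\bar{\mathcal O}^2$. So $\log p_\gamma$ is bounded and holomorphic on a smaller ball, and Cauchy's estimates complete the proof.

4.4. *Proof of Lemma* 4.2. Fix a domain $\mathcal D'$ with $\bar{\mathcal D}\subset\mathcal D'$ and $\bar{\mathcal D}'\subset\mathcal O$, and put $N=d+2$. Since $\gamma_0\in C^{2N-1}$, interior elliptic regularity ([6], Theorem 8.10) and Sobolev embedding give

$$\|u\|_{C^4(\mathcal D')}\le C\|(1-L_0)^Nu\|\tag{4.12}$$

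on the domain of $L_0^N$. That domain contains $C_c^\infty(\mathcal O)$. The min–max principle gives $\lambda_k\ge ck^{2/d}$, and each $e_k$ is bounded by Lemma 4.1.

Let $\delta=\gamma-\gamma_0$, and define

$$\Gamma(u)=\operatorname{div}(\delta_S\nabla u)=(\operatorname{div}\delta_S)\cdot\nabla u+\delta_S:\nabla^2u .$$

Put $a_\delta=\|\delta_S\|_{H^{-2}}+\|\operatorname{div}\delta_S\|_{H^{-2}}$. Multiplication by a $C^2$ function is bounded on $H^{-2}$, so

$$\|\Gamma(u)\|_{H^{-2}}\le Ca_\delta\|u\|_{C^4(\mathcal D')}.\tag{4.13}$$

*The spectral comparison.* Direct calculation gives $(L_\gamma+\lambda_k)e_k=m^{-1}r_k$, where $r_k=\Gamma(e_k)+\lambda_k\delta_me_k$. Pairing with the eigenfunctions of $L_\gamma$, as in (5.32) of [10], we obtain

$$(P_\gamma-P_0)e_k=\tau(-L_\gamma,\lambda_k)\,m^{-1}r_k,\qquad \tau(\lambda,\lambda')=\int_0^\Delta e^{-t\lambda-(\Delta-t)\lambda'}\,dt.\tag{4.14}$$

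The function $\tau$ is symmetric and has no singularity at ties. It satisfies

$$\tau(\lambda,\lambda')\ge\frac{ce^{-\Delta\lambda'}}{1+\lambda}\quad\text{always},\qquad \tau(\lambda,\lambda')\le\frac{Ce^{-\Delta\lambda'}(1+\lambda')}{1+\lambda}\quad\text{if }\lambda\ge\lambda'.\tag{4.15}$$

*Proof of* (4.4). For $v\in C_c^\infty(\mathcal O)$, self-adjointness, (4.14) and (4.15) give

$$\Big|\int r_kv\Big|\le C\|(1-L_\gamma)^{-1}m^{-1}r_k\|\,\|(1-L_\gamma)v\|\le C_k\|(P_\gamma-P_0)e_k\|\,(1+\|S\|_{C^1})\|v\|_{H^2}.$$

Since $r_k$ is supported in $\bar{\mathcal D}$, this bounds $\|r_k\|_{H^{-2}}$.

Because $e_0$ is constant, $\|\mu_\gamma-\mu_0\|\le C\|F(\gamma)-F(\gamma_0)\|$. The same bound, with a constant $C_k$, then holds for $\|(P_\gamma-P_0)e_k\|$ when $k\le k_0$. Outside $\mathcal D$ we have $\mu_\gamma=1/\int m$, so $|\int\delta_m|$, and hence $\|\delta_m\|$, is at most $C\|\mu_\gamma-\mu_0\|$. Therefore

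$$\|\delta_m\|+\|\Gamma(e_k)\|_{H^{-2}}\le C_k(1+\|S\|_{C^1})\|F(\gamma)-F(\gamma_0)\|,\qquad k\le k_0.\tag{4.16}$$

Now let $g$ range over the monomials of degrees one and two. We have

$$\Gamma(x_i)=(\operatorname{div}\delta_S)_i,\qquad\Gamma(x_ix_j)=x_i\Gamma(x_j)+x_j\Gamma(x_i)+2(\delta_S)_{ij},$$

and so $a_\delta\le C\sum_g\|\Gamma(g)\|_{H^{-2}}$.

Take $\chi\in C_c^\infty(\mathcal O)$ equal to 1 on $\mathcal D'$. By (4.12), the eigenfunction expansion of $\chi g$ converges to $g$ in $C^4(\mathcal D')$. Let $u_g$ be its partial sum up to $k_0$. By (4.13), for a sufficiently large $k_0$ not depending on $\gamma$,

$$a_\delta\le C\sum_g\|\Gamma(u_g)\|_{H^{-2}}+\tfrac12a_\delta .$$

Together with (4.16), this proves (4.4).

*Proof of* (4.5). Put $u'=e^{tL_{\gamma'}}e_k$ and $z=e^{tL_\gamma}e_k-u'$. Then

$$\frac12\frac d{dt}\int mz^2=-\int\nabla z\cdot S\nabla z-\int\nabla z\cdot(S-S')\nabla u'-\int(m-m')z\,\partial_tu' .$$

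The spectral theorem gives $\int_0^\Delta(\|\nabla u'\|^2+\|\partial_tu'\|^2)\,dt\le C\|e_k\|_{H^1(\mathcal O)}^2$. Young's and Gronwall's inequalities now yield $\|z(\Delta)\|\le C_k\|\gamma-\gamma'\|_\infty$. Since also $\|\mu_\gamma-\mu_{\gamma'}\|_\infty\le C\|\gamma-\gamma'\|_\infty$, (4.5) follows.

*Proof of* (3.3). Both sides are continuous in the uniform norm, so we may take $\delta\in C_c^\infty(\mathcal D;V)$. Let $\dot p$ and $\dot P$ be the derivatives in direction $\delta$. By Lemma 4.1, $\|\delta\|_I\asymp\|\dot p\|_{L^2(\mathcal O^2)}$.

With adjoints taken in $L^2(\mathcal O)$, invariance gives

$$(I-P_0^*)(\mu_\gamma-\mu_0)=(P_\gamma-P_0)^*\mu_\gamma.$$

The spectral gap makes $I-P_0^*$ boundedly invertible on functions with integral zero. It follows that $\|F(\gamma)-F(\gamma_0)\|\le C\|p_\gamma-p_0\|_{L^2(\mathcal O^2)}$. Applying (4.4) to $\gamma_0+t\delta$ and letting $t\to0$, we obtain $\|\delta\|_*\le C\|\delta\|_I$.

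Conversely, differentiating (4.14) gives

$$\int m_0e_j\dot Pe_k=\tau(\lambda_j,\lambda_k)\Big(\lambda_k\int\delta_me_je_k-\int\nabla e_j\cdot\delta_S\nabla e_k\Big).$$

Sum the squares of these quantities. For each pair of indices, relabel so that $k$ is the smaller one, and use (4.15). This gives

$$\|\delta\|_I^2\le C\sum_ke^{-2\Delta\lambda_k}(1+\lambda_k)^2\Big[\sum_j\Big(\int\delta_me_je_k\Big)^2+\sum_j\frac{\{\int e_j\Gamma(e_k)\}^2}{(1+\lambda_j)^2}\Big].$$

By Parseval's identity, the first inner sum is at most $C\|\delta_m\|^2\|e_k\|_{C(\mathcal D')}^2$. The second is the supremum of $\{\int v\Gamma(e_k)\}^2$ over $\|(1-L_0)v\|_{L^2(m_0)}\le1$. By the interior $H^2$ estimate, it is at most $C\|\Gamma(e_k)\|_{H^{-2}}^2$. Thus (4.12) and (4.13) bound the bracket by $C(1+\lambda_k)^{2N}\|\delta\|_*^2$. The sum over $k$ converges, which proves (3.3).

4.5. *Proof of Lemma* 4.3. Let $\nu$ be $\Pi$ conditioned on $\{\|h\|_\infty\le\varepsilon\}$, and put $G=\int\log(p_{\gamma_\theta}/p_0)\,d\nu$. Lemma 4.1 gives $|G|\le C\varepsilon$ and, since scores have mean zero, $E_0G\ge-C\varepsilon^2$. By Jensen's inequality, (4.2) and (4.3), there is a constant $C_1$ such that, with probability tending to one,

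$$\int e^{\ell_n}\,d\Pi\ge e^{-C_1R^2}.\tag{4.17}$$

Put $\mathcal S=\{\|\theta\|_{H^\beta}\le M_0R\}$. By Fernique's theorem, we can choose $M_0$ so that, for large $n$,

$$E_0\int_{\mathcal S^c}(1+\|\theta\|_{H^\beta})e^{\ell_n}\,d\Pi\le e^{-(C_1+1)R^2}.\tag{4.18}$$

For $M\ge2$, let

$$\mathcal A=\{\theta\in\mathcal S:\|F(\gamma_\theta)-F(\gamma_0)\|>M\varepsilon\}.$$

By (4.5) and the entropy bound, $\mathcal A$ is covered by at most $\exp\{C(R/\varepsilon)^{d/\beta}\}=e^{CR^2}$ sets of the form $\{\|F(\gamma_\theta)-F(\gamma_{\theta'})\|\le\varepsilon\}$ with $\theta'\in\mathcal A$. Here $C$ does not depend on $M$.

Given a centre $\theta'$, choose $k\le k_0$ such that $g=F_k(\gamma_{\theta'})-F_k(\gamma_0)$ has norm greater than $M\varepsilon$. Put $G(x,y)=g(x)e_k(y)$. Then $|G|\le C$ and $E_\theta G^2\le C\|g\|^2$ for all $\theta$. For $\theta$ in the covering set centred at $\theta'$,

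$$E_\theta G-E_0G=\int g\,\{F_k(\gamma_\theta)-F_k(\gamma_0)\}\ge\tfrac12\|g\|^2 .$$

Reject $\theta_0$ when the sample average of $G$ exceeds $E_0G+\frac14\|g\|^2$. By (4.2), both error probabilities are at most $2e^{-cM^2R^2}$. Let $\varphi$ be the maximum of these tests over the centres. For large $M$ we have $E_0\varphi\to0$ and

$$E_0(1-\varphi)\int_{\mathcal A}(1+\|\theta\|_{H^\beta})e^{\ell_n}\,d\Pi\le e^{-(C_1+1)R^2}.\tag{4.19}$$

Since $R$ is a positive power of $n$, (4.17)–(4.19) reduce the lemma to showing that $\mathcal S\setminus\mathcal A\subset B_n$ for large $n$.

Let $\theta\in\mathcal S\setminus\mathcal A$ and $\delta=\gamma_\theta-\gamma_0$. The bounds on the derivatives of $\Phi$ give $\|S\|_{C^1}\le CR$ and $\|\delta\|_{H^2}\le CR^2$. By (4.4), $\|\delta\|_{H^{-2}}\le CR\varepsilon$. Interpolation then gives $\|\delta\|\le CR^2n^{-1/4}$.

Since $\theta_0$ is bounded and $\Phi$ is a diffeomorphism onto an open set, $\min(|h|,1)\le C|\delta|$ pointwise. Also $|h|\le CR$ and $R\le n^{1/16}$. Hence

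$$\|h\|\le CR^3n^{-1/4}\le Cn^{-1/16}.$$

Interpolating with $H^\beta$, and noting that $\beta/4>2+d/2$, we obtain

$$\|h\|_{C^2}\le C\|h\|_{H^{\beta/4}}\le Cn^{-1/32}.$$

In particular, $\|S\|_{C^1}$ is bounded, and a second use of (4.4) gives $\|\delta\|_{H^{-2}}\le C\varepsilon$. Moreover, $\delta=\tilde Jh$, where $\tilde J=\int_0^1D\Phi(\theta_0+th)\,dt$ has an inverse that is bounded in $C^2$ for large $n$. Therefore $\|h\|_{H^{-2}}\le C\varepsilon$, and (4.1) shows that $\theta\in B_n$.

4.6. *Proofs of* (3.8) *and Theorem* 3. Fix $\delta\in C_c^\infty(\mathcal D;V)$. For large $n$, $\gamma_{nt}$ lies in the model. By Lemma 4.1 and (4.2), its log-likelihood ratio against $\gamma_0$ is

$$tn^{-1/2}\sum_is_i(\delta)-\tfrac12t^2\|\delta\|_I^2+o_p(1).$$

The submodel is therefore locally asymptotically normal with information $\|\delta\|_I^2$. By (3.4), $\sqrt n\{T(\gamma_{nt})-T(\gamma_0)\}\to t\dot T\delta$. The local asymptotic minimax theorem ([22], Theorem 3.11.5) bounds the limiting risk in this submodel from below by $(\dot T\delta)^2/\|\delta\|_I^2$. Taking the supremum over $\delta$ gives (3.8).

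If $\sigma<\infty$, then $W_n$ and $n^{-1/2}\sum_is_i(\delta)$ are jointly asymptotically normal, with covariance $\sum_j\langle u_j,\delta\rangle_I\dot Tu_j=\dot T\delta$. The last assertion of Theorem 2 now follows from (4.11) and Le Cam's third lemma.

For Theorem 3, the derivatives of $a$ and $b$ are

$$\dot a=(\delta_S-a_0\delta_m)/m_0,\qquad\dot b=(\operatorname{div}\delta_S-b_0\delta_m)/m_0 .$$

The remainders have $L^2$ norm at most $C\|\delta\|_\infty\|\delta\|_{H^1}\le C\|\delta\|_{H^r}^2$, which gives (3.4).

By (3.3), $\dot a$ and $\dot b$ are bounded maps from $\mathbb T$ into the elements of $H^{-2}$ supported in $\bar{\mathcal D}$. For $q>s$, the inclusion into $H^{-q}$ of the elements of $H^{-s}$ supported in $\bar{\mathcal D}$ has singular values of order $j^{-(q-s)/d}$. It is Hilbert–Schmidt exactly when $q>s+d/2$. This proves (iii), the statement about $\int\psi\cdot b$ following by extending $\psi$ to $H^2(\mathbb R^d)$.

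In cases (i) and (ii), the term involving $\delta_m$ is bounded in $L^2$, and we may vary $\delta_S$ with $\delta_m=0$. So only the term $\delta_S/m_0$ matters.

In case (i), $\delta_S=\eta I$, and Fourier transformation gives

$$\|\eta\|_{H^{-2}}+\|\nabla\eta\|_{H^{-2}}\asymp\|\eta\|_{H^{-1}}.$$

By the Hahn–Banach theorem, $\eta\mapsto\int\psi\eta/m_0$ is bounded in this norm exactly when $\psi/m_0$ is the restriction to $\mathcal D$ of a function in $H^1(\mathbb R^d)$. That is equivalent to $\psi\in H^1(\mathcal D)$. The statement about $H^{-q}$ follows from the inclusion above with $s=1$.

In case (ii), apply the Hahn–Banach theorem to the embedding $\delta_S\mapsto(\delta_S,\operatorname{div}\delta_S)\in H^{-2}\times H^{-2}$. It shows that $\int\psi:\delta_S/m_0$ is bounded exactly when $\psi/m_0=\psi_1+\operatorname{sym}\nabla\psi_2$ on $\mathcal D$, with $\psi_1,\psi_2\in H^2$. By the product rule, multiplication by $m_0$ or $1/m_0$ preserves this class. This proves (ii).
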